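\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Gauduchon metrics and the classification of scalar-flat complex surfaces}
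\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all compact complex surfaces, minimal or not, which have a scalar-flat Hermitian metric, and we show that the metric can always be chosen pluriclosed. For a blown-up ruled surface over a curve of genus $g\geq2$ the condition is $m(X)>2-2g$, where $m(X)$ is an explicit rational number. The metrics come from a general theorem: every Gauduchon class, and in dimension at least three every balanced class, contains a metric of constant Chern scalar curvature.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Problem 41 of S.-T. Yau's list \cite{Yau82} asks the following.

\begin{problem}\label{yau}
Which compact K\"ahler surfaces have zero scalar curvature?
\end{problem}

\noindent The answer involves stability. For instance, a projective bundle $\P(\mathscr E)$ over a curve has a K\"ahler metric of constant scalar curvature exactly when $\mathscr E$ is polystable \cite{ACGT}. For blow-ups, see \cite{LS}. Wang and Yang studied the Hermitian version of the problem, where scalar curvature refers to the Chern connection. Building on \cite{Yang}, they proved the following.

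\begin{theorem}[\cite{WY}]\label{WY}
\begin{enumerate}
\item A compact complex manifold $X$ has a scalar-flat Hermitian metric if and only if it has a Gauduchon metric of zero total scalar curvature. This happens if and only if $c_1^{BC}(X)=0$ or neither $K_X$ nor $K_X^{-1}$ is pseudo-effective.
\item A $\P^1$-bundle $X$ over a curve of genus $g$ has such a metric if and only if $g\geq2$ and $m(X)>2-2g$. Here $m(X)$ is the least self-intersection of a section.
\end{enumerate}
\end{theorem}

\noindent They left open the non-minimal surfaces and the class VII surfaces with $b_2>0$. Moreover, their metrics are obtained by a conformal change, which destroys the Gauduchon condition. In this paper we remove both limitations.

We start with the metrics. Recall that $\omega$ is \emph{Gauduchon} if $\p\bp\omega^{n-1}=0$ and \emph{balanced} if $d\omega^{n-1}=0$. Its \emph{class} is the Aeppli class of $\omega^{n-1}$ in the first case and the Bott--Chern class in the second. The total scalar curvature depends only on the class.

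\begin{theorem}\label{csc}
Let $X$ be a compact complex manifold of dimension $n$.
\begin{enumerate}
\item If $n\geq2$, every Gauduchon class contains a Gauduchon metric of constant Chern scalar curvature.
\item If $n\geq3$, every balanced class contains a balanced metric of constant Chern scalar curvature.
\end{enumerate}
In particular, such a class contains a scalar-flat metric if and only if its total scalar curvature is zero.
\end{theorem}

\noindent Part (2) is false for $n=2$, where balanced means K\"ahler. If the Gauduchon condition is dropped, constant scalar curvature can be achieved in every conformal class of non-positive Gauduchon degree \cite{ACS}, but not always in positive degree \cite{CY}. Explicit Hermitian examples on ruled surfaces were given by Koca--Lejmi \cite{KL}. Balanced examples on blow-ups of Chern--Ricci flat manifolds were given by Fusi--Giusti \cite{FG}. Balanced metrics of positive \emph{total} scalar curvature on uniruled manifolds were found in \cite{CRS}.

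\begin{corollary}\label{upgrade}
If a compact complex manifold of dimension $n\geq2$ has a scalar-flat Hermitian metric, then it has a scalar-flat Gauduchon metric. If it is projective and $n\geq3$, then it has a scalar-flat balanced metric.
\end{corollary}

The same method prescribes the volume form.

\begin{theorem}\label{volume}
Let $\omega_0$ be a Gauduchon metric with $n\geq2$, or a balanced metric with $n\geq3$. For every smooth volume form $\Omega<\omega_0^n$, the class of $\omega_0$ contains a metric with $\omega^n=\Omega$. Hence every representative of $2\pi c_1^{BC}(X)$ is the Chern--Ricci form of a metric in this class.
\end{theorem}

\noindent For Gauduchon metrics, the last assertion is the theorem of Sz\'ekelyhidi--Tosatti--Weinkove \cite{STW}. For balanced metrics it solves the problem raised by Fu--Wang--Wu \cite{FWW} (see also \cite{To}). To our knowledge this was known only under additional hypotheses, such as the existence of an astheno-K\"ahler metric \cite{STW}.

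We turn to surfaces, where Gauduchon metrics are also called \emph{pluriclosed}. By a \emph{ruled surface} we mean a smooth projective surface $X\to C$ with general fibre $\P^1$. It need not be minimal. Given a section $\Sigma$, contract all fibre components disjoint from $\Sigma$. This gives a morphism $\pi_\Sigma:X\to S$ onto a $\P^1$-bundle, with an effective exceptional divisor $K_{X/S}=K_X-\pi_\Sigma^*K_S$. Let $F_p$ be the fibre of $X$ over $p\in C$, with multiplicities. Let $\tau_p(\Sigma)$ be the least $t\geq0$ such that $tF_p$ dominates the part of $K_{X/S}$ over $p$. Put
\[
m(\Sigma)=\Sigma^2+\sum_{p\in C}\tau_p(\Sigma),\qquad m(X)=\min_\Sigma m(\Sigma)\in\Q .
\]
For a $\P^1$-bundle this is the number in Theorem \ref{WY}.

\begin{theorem}\label{ruled}
Let $X$ be a ruled surface over a curve $C$ of genus $g\geq1$. The following are equivalent.
\begin{enumerate}
\item $X$ has a scalar-flat Hermitian metric.
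\item $X$ has a scalar-flat pluriclosed metric.
\item $m(X)>2-2g$. If $g=1$, then in addition $X$ is not minimal, and $-K_X$ is not numerically equivalent to a smooth curve which is an unramified (possibly disconnected) double cover of $C$.
\end{enumerate}
\end{theorem}

To state the full classification, let $\pi:X\to S$ be the minimal model of a class VII surface. Degrees are taken with respect to any Gauduchon metric on $S$.

If $S$ is a Hopf surface and $Z\subset S$ is an irreducible curve, let $\tau_Z$ be the least $t\geq0$ such that $t\pi^*Z$ dominates the part of $K_{X/S}$ over $Z$.

If $b_2(S)>0$, we define a divisor $A_S$ in the following cases only. For a parabolic Inoue surface, $A_S$ is the sum of all its curves. For an Inoue--Hirzebruch or intermediate Kato surface, $A_S$ is the unique $\Q$-divisor numerically equivalent to $-K_S$.

\begin{theorem}\label{all}
A compact complex surface $X$ has a scalar-flat Hermitian metric, or equivalently a scalar-flat pluriclosed metric, if and only if it is one of the following:
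\begin{enumerate}
\item a minimal surface of Kodaira dimension zero;
\item a rational surface with $H^0(X,K_X^{-k})=0$ for all $k\geq1$;
\item an irrational ruled surface satisfying Theorem \ref{ruled}(3);
\item a blow-up of a Hopf surface $S$ such that some blown-up point lies on no curve of $S$, or $\sum_Z\tau_Z\deg Z>\deg K_S^{-1}$;
\item a class VII surface with $b_2(S)>0$ such that $A_S$ is not defined, or $\deg A_S>\deg K_S^{-1}$, or $\pi^*A_S-K_{X/S}$ is not effective.
\end{enumerate}
\end{theorem}

\begin{remark}
The algebraic criterion behind (2) is due to Sakai \cite{Sa}. It is a cohomological condition, and we do not list the configurations of points which satisfy it. Cases (4) and (5) rest on Teleman's description of the pseudo-effective cone \cite{Tel06} and on a theorem of Dloussky \cite{Dl}. For minimal surfaces, the anticanonical analysis is essentially contained in those papers. We do not use the global spherical shell conjecture, whose proof was recently announced in \cite{Op}. Problem \ref{yau} itself, for K\"ahler metrics, is not addressed here.
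\end{remark}

Section \ref{back} fixes notation. In Section \ref{perturb} we lower the volume form of a metric by small-scale oscillations and prove Theorem \ref{volume}. Section \ref{constant} contains the proofs of Theorem \ref{csc} and Corollary \ref{upgrade}. Theorems \ref{ruled} and \ref{all} are proved in Sections \ref{secruled} and \ref{secall}, and Section \ref{exs} gives examples.

\section{Background materials}\label{back}

All manifolds are connected. On $\C^n$ we write $\beta_j=i\,dz_j\wedge d\bar z_j$ and $\beta=\sum\beta_j$. Lengths are normalized so that $\beta$ gives the usual distance.

\subsection{Scalar curvature and $(n-1,n-1)$-forms}
For a volume form $\Omega$ put $\Ric(\Omega)=-\ddb\log\Omega$. The Chern scalar curvature $s$ of $\omega$ is given by $s\,\omega^n=n\Ric(\omega^n)\wedge\omega^{n-1}$.

Every positive $(n-1,n-1)$-form $\Psi$ equals $\omega^{n-1}$ for a unique Hermitian metric $\omega$ \cite{Mi}. We write $V(\Psi)=\omega^n$. In an $\omega$-unitary frame, a real $(n-1,n-1)$-form $h$ is given by a Hermitian matrix $\widehat h$, normalized by $\widehat\Psi=I$. Then
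\begin{equation}\label{det}
\tr\widehat h=n\frac{h\wedge\omega}{\omega^n},\qquad (n-1)\log\frac{V(\Psi+h)}{V(\Psi)}=\log\det(I+\widehat h).
\end{equation}

\subsection{Gauduchon and balanced classes}
For an $(n-2,n-1)$-form $\gamma$ put $\D\gamma=\p\gamma+\overline{\p\gamma}$. If $\gamma=\frac i2\bp\Gamma$ with $\Gamma$ real, then $\D\gamma=\ddb\Gamma$. We treat two cases at once.
\begin{itemize}
\item[(G)] $n\geq2$ and $\p\bp\Psi=0$. Every $\gamma$ is called \emph{admissible}.
\item[(B)] $n\geq3$ and $d\Psi=0$. The \emph{admissible} forms are $\gamma=\frac i2\bp\Gamma$ with $\Gamma$ real. Cut-offs are applied to $\Gamma$.
\end{itemize}
The class of $\Psi$ consists of the positive forms $\Psi+\D\gamma$ with $\gamma$ smooth and admissible. The number $d(\Psi)=\int_X\Ric(\Omega)\wedge\Psi$ depends only on this class. We use two standard facts.

\begin{lemma}\label{poisson}
Let $\Psi>0$ be of class $C^\alpha$, with $\p\bp\Psi=0$ as a current. The operator $f\mapsto\ddb f\wedge\Psi$ maps $C^{2,\alpha}/\R$ isomorphically onto the top forms of class $C^\alpha$ with integral zero. In particular, if $\Psi$ and $\nu$ are smooth and $\int_X\nu=d(\Psi)$, then $\Ric(\Omega)\wedge\Psi=\nu$ for some smooth volume form $\Omega$.
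\end{lemma}

\noindent Indeed, the operator has index zero, its kernel consists of the constants, and the forms in its image have integral zero.

\begin{lemma}\label{poincare}
On a ball in $\C^n$, a smooth real $(n-1,n-1)$-form which is $\p\bp$-closed (respectively closed) equals $\D\gamma$ (respectively $\ddb\Gamma$). If the form is small in the $C^\infty$ topology, then $\gamma$ (respectively $\Gamma$) can be chosen small.
\end{lemma}

\noindent This is the Poincar\'e lemma for Aeppli and Bott--Chern cohomology, combined with the open mapping theorem.

\section{Perturbations of the volume form}\label{perturb}

The idea of this section is Nash's \cite{Nash}: a rapid oscillation of amplitude $a$ has a definite effect of order $a^2$. To obtain an exact smooth solution we correct the error with a screened Laplacian, in the spirit of G\"unther \cite{Gu}.

Fix $\alpha=1/(n+2)$. Given $\omega$ and $0<r\leq1$, let $\|T\|_r=\sup|T|+r^\alpha[T]_\alpha$. This is the $C^\alpha$ norm for the metric $r^{-2}\omega$.

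\begin{proposition}\label{step}
For each $\theta\in(0,1]$ there is $a_0=a_0(n,\theta)>0$ with the following property. Let $\omega$ be a smooth Hermitian metric on $X$, let $0<a\leq a_0$, and let $r$ be sufficiently small in terms of $\omega,a,\theta$. Let $u$ be a real function and $k$ a real $(n-1,n-1)$-form, both of class $C^\alpha$, with
\[
\inf u\geq\theta/2,\qquad\|u\|_r\leq3,\qquad\|\widehat k\|_r\leq a^3 .
\]
Then there is an admissible $\gamma\in C^{1,\alpha}$, depending continuously on $(u,k)$, such that $h=\D\gamma$ satisfies
\[
\log\det(I+\widehat k+\widehat h)=-a^2u,\qquad\|\widehat k+\widehat h\|_r\leq\tfrac12,\qquad\sup|\gamma|_\omega\leq r .
\]
If $u$ and $k$ are of class $C^{l,\alpha}$, then $\gamma$ is of class $C^{l+1,\alpha}$.
\end{proposition}

The point is that $a_0$ does not depend on $\omega$. We first construct the oscillation.

\begin{lemma}\label{bump}
On $(\C^n,\beta)$ there is a smooth admissible $\gamma_0$, supported in $\{|z|<1/2\}$, such that $H=\D\gamma_0$ satisfies $\tr\widehat H\equiv0$ and $H(0)\neq0$.
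\end{lemma}

\begin{proof}
Choose an admissible $\gamma_1$, supported in $\{|z|<1/2\}$, which near $0$ is given by
\[
\gamma_1=\tfrac i2z_1^2\bar z_1\,d\bar z_2\quad(n=2),\qquad
\gamma_1=\tfrac i8\bp\big(|z_1|^4(\beta_2-\beta_3)\wedge\beta_4\wedge\dots\wedge\beta_n\big)\quad(n\geq3).
\]
Near $0$ we have $\D\gamma_1=|z_1|^2\Theta$, where $\Theta\neq0$ is constant and trace-free. So $\sigma=\tr\widehat{\D\gamma_1}$ vanishes near $0$. Let $\Delta_0=\sum\p_j\p_{\bar j}$ act on coefficients, and put $\gamma_0=\Delta_0\gamma_1-\frac i2\bp(\sigma\beta^{n-2})$. Then $\tr\widehat H=\Delta_0\sigma-\Delta_0\sigma=0$ and $H(0)=\Theta$.
\end{proof}

\begin{proof}[The proof of Proposition \ref{step}]
Replace $\omega$ by $r^{-2}\omega$, and write $\|\cdot\|$ for its $C^\alpha$ norm. The matrices $\widehat h,\widehat k$ are unchanged if $h,k$ are scaled like $\omega^{n-1}$. Since $\gamma$ has degree $2n-3$, the required bound on $\gamma$ becomes $\sup|\gamma|\leq1$.

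Each point is the centre of holomorphic coordinates $\zeta$ in which $\omega=\beta+O(r)$, with all derivatives, on balls of any fixed radius. This is uniform in the point. The constants in $O(r)$ may depend on $\omega$. The constants $A,C,c$ below depend only on $n$, once $r$ is small.

Choose a maximal set $\{x_j\}$ of points at mutual distance at least $2$, with such coordinates $\zeta_j$. The balls $\{|\zeta_j|\leq5/2\}$ cover $X$, and the balls $\{|\zeta_j|<3\}$ have bounded overlap. Put
\[
\gamma_j=\zeta_j^*\gamma_0,\qquad H_j=\D\gamma_j,\qquad w_j=\tfrac12|\widehat H_j|^2,\qquad w=\sum w_j .
\]
The supports of the $H_j$ are disjoint, $\|w\|\leq C$, and $\|\tr\widehat H_j\|=O(r)$.

\smallskip
\emph{Step 1. The linear operator.} Let $\Delta=\tr_\omega\ddb$ and $0<\eps\leq1$. Since $w\geq0$ and $w\not\equiv0$, the maximum principle shows that $\eps w-\Delta$ has an inverse $G$, which preserves positivity. We claim that, for $r$ small in terms of $\eps$, the function $\varphi=Gv$ satisfies
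\begin{equation}\label{G}
\eps\sup|\varphi|+\eps^{1/2}\sup|d\varphi|\leq C\sup|v|,\qquad\eps\|\varphi\|_{C^{2,\alpha}}\leq C\|v\|,
\end{equation}
and that $\eps\varphi\geq c\inf v$ if $v\geq0$.

The lower bound follows by comparison with a constant. For the upper bound, choose $\delta>0$ such that $w_0=\frac12|\widehat H|^2$ is positive on $\{|\zeta|\leq\delta\}$. Let $\chi_0=(9-|\zeta|^2)_+^l$. For $|\zeta|<3$,
\[
\Delta_0\chi_0=l(9-|\zeta|^2)^{l-2}\big((l-1)|\zeta|^2-n(9-|\zeta|^2)\big).
\]
Fix $l\geq4$ so large that this is positive for $\delta\leq|\zeta|<3$. Then fix $A$ so large that $\Delta_0\chi_0+Aw_0>0$ for all $|\zeta|<3$. For small $r$, the function $\chi=\sum\chi_0(\zeta_j)$ satisfies $0\leq\chi\leq C$ and $\Delta\chi+Aw\geq c$ on $X$. Hence $b=A/\eps+\max\chi-\chi$ satisfies
\[
(\eps w-\Delta)b\geq c,\qquad 0<b\leq C/\eps .
\]
Comparison with $b$ gives $\eps\sup|\varphi|\leq C\sup|v|$, and therefore $|\Delta\varphi|\leq C\sup|v|$. The interior gradient estimate on balls of radius $\eps^{-1/2}$ and the Schauder estimate on unit balls now give \eqref{G}.

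\smallskip
\emph{Step 2. The ansatz.} Let $\mathcal U=\{v\in C^\alpha:\inf v\geq\theta/4,\ \|v\|\leq4\}$, a closed convex set. For $v\in\mathcal U$ put $\varphi=Gv$ and $t_j=\eps\varphi(x_j)$, so that $c\theta/4\leq t_j\leq4C$. Define
\[
\gamma(v)=a\sum_j\sqrt{t_j}\,\gamma_j+a^2\tfrac i2\bp(\varphi\,\omega^{n-2}),\qquad
h(v)=a\sum_j\sqrt{t_j}\,H_j+a^2P\varphi,
\]
where $P\varphi=\ddb(\varphi\,\omega^{n-2})$. The operator $\varphi\mapsto\tr\widehat{P\varphi}-\Delta\varphi$ has order one, with coefficients $O(r)$.

Now use $\log\det(I+B)=\tr B-\frac12|B|^2+O(|B|^3)$ and $\eps w\varphi-\Delta\varphi=v$. We obtain
\[
-a^{-2}\log\det\big(I+\widehat k+\widehat{h(v)}\big)=v+\mathcal R(v),
\]
where
\[
\mathcal R(v)=\sum_jw_j(t_j-\eps\varphi)-\frac1a\sum_j\sqrt{t_j}\,\tr\widehat H_j-\big(\tr\widehat{P\varphi}-\Delta\varphi\big)+\mathcal R'(v).
\]
The term $\mathcal R'$ collects $-a^{-2}\tr\widehat k$, the remaining quadratic terms and the cubic remainder.

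We bound the norm and the Lipschitz constant of each term, as a map $\mathcal U\to C^\alpha$. The first term is linear in $v$. It has norm at most $C\eps^{1/2}$, by the gradient bound in \eqref{G}. For fixed $\eps$ and $\theta$, the second and third terms are $O(r/a)$. Since $C^\alpha$ is a Banach algebra and $\|\widehat k\|\leq a^3$, the last term is bounded by $C(n,\eps,\theta)\,a$ for small $a$.

Choose first $\eps$ and then $a_0$, both in terms of $n$ and $\theta$ only. Then, for $a\leq a_0$, choose $r$. We can arrange that $\|\mathcal R\|\leq\theta/4$ on $\mathcal U$ and that $\mathcal R$ is $\frac12$-Lipschitz. We can also arrange that $\|\widehat k+\widehat{h(v)}\|\leq\frac12$ and $\sup|\gamma(v)|\leq1$. Then $v\mapsto u-\mathcal R(v)$ is a contraction of $\mathcal U$. Its fixed point depends continuously on $(u,k)$ and gives the required $\gamma$.

\smallskip
\emph{Step 3. Regularity.} Regard the numbers $t_j$ as fixed. Then $\varphi\in C^{2,\alpha}$ solves a scalar second order equation. It is elliptic, because $I+\widehat k+\widehat h>0$ and $i\xi\wedge\bar\xi\wedge\omega^{n-2}$ is semipositive and non-zero for each $(1,0)$-covector $\xi\neq0$. Difference quotients and Schauder estimates show that $\varphi\in C^{l+2,\alpha}$ if $u,k\in C^{l,\alpha}$.
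\end{proof}

\begin{proof}[The proof of Theorem \ref{volume}]
Let $\kappa_0=(n-1)\log(\omega_0^n/\Omega)>0$, $\kappa=\kappa_0/\max\kappa_0$ and $\theta=\min\kappa$. Choose $N$ so large that $a^2=N^{-1}\max\kappa_0$ satisfies $a\leq a_0(n,\theta)$. For any metric, $\|\kappa\|_r\leq2$ when $r$ is small. Apply Proposition \ref{step} successively $N$ times, with $u=\kappa$ and $k=0$. By \eqref{det}, the last metric has volume form $\Omega$. For the final assertion, note that the given representative is $\Ric(\Omega)$ for some $\Omega$, and that $\Omega$ may be multiplied by a small constant.
\end{proof}

\section{Gauduchon and balanced metrics with constant scalar curvature}\label{constant}

We first solve the scalar curvature equation with the volume form decoupled from the metric. We then close the gap between $V(\Psi)$ and $\Omega$ in finitely many steps.

\begin{definition}
Let $\Psi>0$ be smooth and satisfy (G) or (B), and let $\Omega$ be a smooth volume form. We call $(\Psi,\Omega)$ a \emph{good pair} with constant $c\in\R$ if
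\[
\Ric(\Omega)\wedge\Psi=c\,\Omega
\]
and, in case $c>0$, the form $\Ric(\Omega)$ is positive definite at some point.
\end{definition}

\subsection{Existence of good pairs}

\begin{proposition}\label{good}
Every class contains a form $\Psi$ which belongs to a good pair.
\end{proposition}

\begin{proof}
Let $d=d(\Psi)$. If $d=0$, apply Lemma \ref{poisson} with $\nu=0$. If $d<0$, choose $\Omega_0$ with $\nu=\Ric(\Omega_0)\wedge\Psi<0$. The equation $\ddb f\wedge\Psi=e^f\Omega_0+\nu$ has ordered constant sub- and supersolutions. So it has a smooth solution, and $(\Psi,e^f\Omega_0)$ is good with $c=-1$.

Suppose $d>0$. We will concentrate $\Omega$ in many small Fubini--Study caps. Choose coordinates in which $\Psi=\beta^{n-1}$ at the origin. Dilate them, apply Lemma \ref{poincare} to $\Psi-\beta^{n-1}$, and cut off the potential. After this change within the class, we may assume that $\Psi=\beta^{n-1}$ on a coordinate ball $U$.

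\smallskip
\emph{Step 1. Small sources.} Divide a fixed closed cube in $U$ into $N$ equal cubes, with centres $x_j$. Define $R$ by $(2\pi)^nR^{2n-2}=d/N$. For large $N$, $R$ is much smaller than the side of the small cubes. Near $x_j$ we use the coordinate $\zeta=(z-x_j)/R$.

Let $\nu_j\geq0$ be a smooth radial top form, supported in $\{|\zeta|<1/2\}$, with integral $d/N$. Put $\nu=\sum\nu_j$, and solve $\Ric(\Omega_0)\wedge\Psi=\nu$.

On $U$, the function $\log(\Omega_0/\beta^n)$ is the Newtonian potential of $\nu$ plus a harmonic function. The mass of $\nu$ is fixed, so this harmonic function is bounded in $L^1(U)$ modulo constants. Its gradient on the cube is therefore bounded independently of $N$. On the ball $\{|\zeta|<5\}$ about $x_j$, the potentials of the $\nu_l$ with $l\neq j$ have total gradient at most
\[
CN^{-1}\sum_{l\neq j}|x_l-x_j|^{1-2n}\leq C .
\]
So on this ball, $\log(\Omega_0/\beta^n)$ is the sum of a constant, a harmonic function of size $O(R)$, and the potential of $\nu_j$. For $|\zeta|\geq1/2$ the latter equals $|\zeta|^{2-2n}/(n-1)$. Its complex Hessian is non-degenerate.

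\smallskip
\emph{Step 2. Making the data radial.} For a volume form $\Omega$, let $u$ denote, on each of these balls, the difference between $\log(\Omega/\beta^n)$ and its spherical average. Let $\chi$ be a cut-off function equal to $1$ for $|\zeta|\leq2$ and supported in $\{|\zeta|<3\}$. Put $T\Omega=e^{-\chi u}\Omega$ on the balls, and $T\Omega=\Omega$ elsewhere.

By Lemma \ref{poisson} and the implicit function theorem, for small $\eps>0$ there are a volume form $\Omega$ and a constant $\lambda$ with
\[
\Ric(\Omega)\wedge\Psi=\eps\,T\Omega+\lambda\nu .
\]
By elliptic regularity $\Omega$ is smooth, and $(\Omega,\lambda)\to(\Omega_0,1)$ smoothly as $\eps\to0$. The right side is radial for $|\zeta|<2$, so $u$ is harmonic there.

Take $N$ large and then $\eps$ small. In the coordinate $\zeta$, the function $u$ is then as small as we wish in $C^\infty$. Also, on $\{1\leq|\zeta|\leq4\}$, the form $\rho=\Ric(T\Omega)$ is as close as we wish to $-\ddb|\zeta|^{2-2n}/(n-1)$. We have
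\[
\rho\wedge\Psi=\eps\,T\Omega+\lambda\nu+\sum_j\ddb(\chi u\Psi).
\]

We remove the last term, one ball at a time. By Lemma \ref{poincare}, $u\Psi=\D\gamma$ on $\{|\zeta|<2\}$ with $\gamma$ small. Here smallness is measured in the coordinate $\zeta$, after division by $R^{2n-2}$. Let $\chi_1$ be a cut-off function equal to $1$ for $|\zeta|\leq3/2$ and supported in $\{|\zeta|<2\}$. The form $\Xi=\chi u\Psi-\D(\chi_1\gamma)$ is small and supported in $\{3/2\leq|\zeta|\leq3\}$. It satisfies $\ddb\Xi=\ddb(\chi u\Psi)$.

On this annulus $\rho$ is non-degenerate. If $n\geq3$, we can therefore solve the algebraic equation $\rho\wedge\Gamma=-\Xi$, and we put $\gamma'=\frac i2\bp\Gamma$. If $n=2$, we solve $\rho\wedge\gamma'=-\frac i2\bp\Xi$. In both cases $\gamma'$ is admissible, small and supported in the annulus. Since $\rho$ is closed, $\rho\wedge\D\gamma'=-\ddb\Xi$.

Add these forms $\D\gamma'$ to $\Psi$, which remains positive, and replace $\Omega$ by $T\Omega$. We now have
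\begin{equation}\label{almost}
\Ric(\Omega)\wedge\Psi=\eps\,\Omega+\lambda\nu .
\end{equation}
Moreover, on each ball $\{|\zeta|<3/2\}$ we have $\Psi=\beta^{n-1}$, and $\Omega$ is radial.

\smallskip
\emph{Step 3. Filling in the balls.} Fix $j$ and let $t=\log|z-x_j|^2$. Consider the radial data
\[
\Psi=(\ddb g(t))^{n-1},\qquad\Omega=e^{f(t)}\beta^n,\qquad M=(g')^{n-1}.
\]
Away from the centre, $\ddb g$ is positive if $g'>0$ and $M'>0$. With $\mu=i\p t\wedge\bp t\wedge(\ddb t)^{n-1}$, one has $\ddb f\wedge\Psi=(Mf')'\mu$ and $\beta^n=ne^{nt}\mu$. Put $y=-Mf'$ and $p=n\eps e^{f+nt}$. The equation $\Ric(\Omega)\wedge\Psi=\eps\Omega$ becomes
\begin{equation}\label{ode}
\frac{dy}{dt}=p,\qquad\frac{dp}{dy}=n-\frac yM .
\end{equation}

Near the sphere $|\zeta|=1$, the data in \eqref{almost} solve \eqref{ode} with $M=e^{(n-1)t}$. Let $y_1,p_1,M_1$ be their values on this sphere. As $\eps\to0$ we have $y_1\to M_1=R^{2n-2}$ and $p_1\to0$, with $p_1>0$. Near $y_1$, the given $M$ is a function $M_*(y)$ with positive derivative.

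Define $B_0$ by $ny_1-\frac n{n+1}y_1^{1+1/n}/B_0=p_1$. For small $\eps$, the number $B_0y_1^{1-1/n}$ is close to $M_1/(n+1)$, and hence less than $M_1$. Let $\eta>0$ be small. Let $\psi(y)$ be a smooth non-decreasing function, equal to $0$ for $y\leq y_1-\eta$ and to $1$ near $y_1$. For $B$ near $B_0$ and $0<y\leq y_1$, define
\[
M(y)=(1-\psi)By^{1-1/n}+\psi M_*(y),\qquad p(y)=ny-\int_0^y\frac{\xi\,d\xi}{M(\xi)} .
\]
Then $dM/dy>0$, and $p(y_1)=ny_1-\frac n{n+1}y_1^{1+1/n}/B+O(\eta)$. By the intermediate value theorem, we can choose $B$ so that $p(y_1)=p_1$. On $[y_1-\eta,y_1]$ we have $p=p_1+O(\eta)>0$. On $[0,y_1-\eta]$ the function $p$ is concave, and $p(0)=0$. Hence $p>0$ on $(0,y_1]$.

Define $t$ by $dt=dy/p$ and $t(y_1)=\log R^2$. Recover $f$ from $p$, and $g$ from $M$, with $g=e^t$ near the sphere. This solves \eqref{ode} and agrees with the given data near $|\zeta|=1$.

For small $y$, put $x=y^{1/n}/((n+1)B)$. Then $p=ny(1-x)$, so $dx/dt=x(1-x)$. Also $f'=-(n+1)x$, and $g'$ is a positive multiple of $x$. Thus $t\to-\infty$ as $y\to0$. Near the centre, up to additive constants,
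\[
g=b_1\log(1+b_2|z-x_j|^2),\qquad f=-(n+1)\log(1+b_2|z-x_j|^2),
\]
with $b_1,b_2>0$. So the new data are smooth, and $\Psi>0$ and $\Ric(\Omega)>0$ at $x_j$. Finally,
\[
(\ddb g)^{n-1}-\beta^{n-1}=\ddb\Big((g-e^t)\sum_{l=0}^{n-2}(\ddb g)^l\wedge\beta^{n-2-l}\Big),
\]
and the potential has compact support in the ball. So the class is unchanged. After doing this for every $j$, we have a good pair with $c=\eps$.
\end{proof}

\subsection{Deformation of good pairs}

\begin{lemma}\label{stable}
Let $(\Psi,\Omega)$ be a good pair and let $\rho=\Ric(\Omega)$. There is a finite-dimensional space $\mathcal K$ of forms $\D\gamma$, with $\gamma$ smooth and admissible, with the following property. Near $0\in C^\alpha$ there is a continuous map $f\mapsto(\phi,k)\in C^{2,\alpha}\times\mathcal K$, with $0\mapsto(0,0)$, such that
\begin{equation}\label{st}
(\rho-\ddb\phi)\wedge(\Psi+k)=c\,e^{\phi+f}\Omega .
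\end{equation}
\end{lemma}

\begin{proof}
If $c=0$, take $\phi=0$ and $k=0$. Otherwise, by the implicit function theorem, it suffices to choose $\mathcal K$ so that the Fredholm operator
\[
(\phi,k)\longmapsto\ddb\phi\wedge\Psi+c\,\phi\,\Omega-\rho\wedge k
\]
is onto. If $c<0$, the maximum principle allows $\mathcal K=0$.

Let $c>0$. The cokernel of the operator in $\phi$ alone is finite-dimensional. It is represented by the smooth functions $v$ with $\ddb(v\Psi)+cv\Omega=0$. So it suffices to show that such a $v$ vanishes if $\int v\rho\wedge\D\gamma=0$ for all admissible $\gamma$.

In case (G) this condition says that $dv\wedge\rho=0$. In case (B) it says that $\ddb v\wedge\rho=0$. On the open set where $\rho>0$, we get $dv=0$ in case (G), and $\p\bp v=0$ in case (B), since then $n\geq3$. In both cases $\p\bp(v\Psi)=0$ on this set, so $v=0$ there. Aronszajn's unique continuation theorem \cite{Ar} gives $v\equiv0$.
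\end{proof}

\begin{proposition}\label{iterate}
Let $(\Psi,\Omega)$ be a good pair. Let $\kappa$ be smooth with $\theta\leq\kappa\leq1$, and let $0<a\leq a_0(n,\theta)$. Then there is a good pair $(\Psi',\Omega')$, with the same class and the same constant, such that
\begin{equation}\label{gap}
(n-1)\log\frac{V(\Psi')}{\Omega'}=(n-1)\log\frac{V(\Psi)}{\Omega}-a^2\kappa .
\end{equation}
\end{proposition}

\begin{proof}
Write $\Psi=\omega^{n-1}$, and let $\mathcal B=\{f\in C^\alpha:\|f\|_1\leq\delta\}$. For $f\in\mathcal B$, take $(\phi,k)$ from Lemma \ref{stable} and put
\[
u=\kappa-(n-1)a^{-2}(\phi+f).
\]
Since $\|\cdot\|_r\leq\|\cdot\|_1$, we can fix $\delta$ so that $(u,k)$ satisfies the hypotheses of Proposition \ref{step} for all small $r$. Let $h=\D\gamma$ be given by that proposition, and put
\[
\Psi'=\Psi+k+h,\qquad\Omega'=e^{\phi+f}\Omega,\qquad\rho_f=\rho-\ddb\phi .
\]
Then $\frac12\Psi\leq\Psi'\leq\frac32\Psi$, and \eqref{gap} holds by \eqref{det}.

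The form $\rho_f$ is closed, so $\int\rho_f\wedge h=0$. By Lemma \ref{poisson} there is a unique $F\in C^{2,\alpha}$ with
\begin{equation}\label{F}
\ddb F\wedge\Psi'=\rho_f\wedge h,\qquad\int_XF\omega^n=0,
\end{equation}
and it depends continuously on $f$. If $F=f$, then \eqref{st} and \eqref{F} give $\Ric(\Omega')\wedge\Psi'=c\,\Omega'$. So we look for a fixed point of $f\mapsto F$.

In what follows, $C$ is independent of $r$ and $f$. Note that $\rho_f$ is bounded in $C^\alpha$. Since $\int\ddb(F^2)\wedge\Psi'=0$, we have
\[
\int_Xi\p F\wedge\bp F\wedge\Psi'=-\int_XF\rho_f\wedge\D\gamma\leq C\sup|\gamma|\,\|dF\|_{L^2}\leq Cr\|dF\|_{L^2}.
\]
By the Poincar\'e inequality, $\|F\|_{L^2}\leq Cr$.

Equation \eqref{F} is uniformly elliptic with bounded right side. The local maximum principle \cite[Theorem 9.20]{GT} requires no continuity of the coefficients. On balls of small radius $\varrho$ it gives
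\[
\sup|F|\leq C\big(\varrho^{-n}\|F\|_{L^2}+\varrho^2\big).
\]
Taking $\varrho=r^\alpha$, we obtain $\sup|F|\leq Cr^{2\alpha}$.

For the metric $r^{-2}\omega$, the coefficients of \eqref{F} are bounded in $C^\alpha$, and the right side is $O(r^2)$ in $C^\alpha$. By the Schauder estimate, the $C^{2,\alpha}$ norm of $F$ for this metric is at most $Cr^{2\alpha}$. In particular $\|F\|_1\leq r^{-\alpha}\|F\|_r\leq Cr^\alpha$.

Fix $r$ with $Cr^\alpha\leq\delta$. Then $f\mapsto F$ is a continuous compact map of $\mathcal B$ to itself. By Schauder's theorem it has a fixed point $f$.

If $f\in C^{l,\alpha}$, then $\phi\in C^{l+2,\alpha}$ by \eqref{st}, and $h\in C^{l,\alpha}$ by Proposition \ref{step}. Then \eqref{F} gives $f\in C^{l+2,\alpha}$. Hence $f$, $\phi$ and $\gamma$ are smooth.

It remains to check the positivity condition when $c>0$. Near a point where $\rho>0$, Taylor's formula provides a function $q$ with $\ddb q>0$ such that $\log(\Omega/\beta^n)+q$ has a strict local maximum. If $\delta$ was chosen small enough, then $\log(\Omega'/\beta^n)+q$ also has a local maximum nearby. At that point $\Ric(\Omega')\geq\ddb q>0$.
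\end{proof}

\begin{proof}[The proof of Theorem \ref{csc}]
Take a good pair from Proposition \ref{good}. Replacing $(\Omega,c)$ by $(\lambda\Omega,c/\lambda)$ with $\lambda>0$ small, we may assume that $\kappa_0=(n-1)\log(V(\Psi)/\Omega)$ is positive. Define $\kappa,\theta,N,a$ from $\kappa_0$ as in the proof of Theorem \ref{volume}. Since $a_0$ does not depend on the pair, we can apply Proposition \ref{iterate} successively $N$ times. We reach a good pair with $V(\Psi)=\Omega$. The metric $\omega$ with $\omega^{n-1}=\Psi$ has scalar curvature $nc$.
\end{proof}

\begin{proof}[The proof of Corollary \ref{upgrade}]
The first assertion follows from Theorems \ref{WY}(1) and \ref{csc}. Let $X$ be projective. If $c_1^{BC}(X)=0$, any K\"ahler class has zero total scalar curvature. Otherwise neither $K_X$ nor $K_X^{-1}$ is pseudo-effective. By Witt Nystr\"om \cite{WN}, the closure of the balanced cone of a projective manifold is dual to the pseudo-effective cone. So there are closed positive forms $\Psi_\pm$ with $\pm d(\Psi_\pm)>0$. Some convex combination of them has $d=0$. In both cases Theorem \ref{csc}(2) applies.
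\end{proof}

\section{Classification of ruled surfaces with scalar-flat metrics}\label{secruled}

Let $X\to C$ be a ruled surface with $g\geq1$. Let $F$ be the class of a fibre, and let $\equiv$ denote numerical equivalence.

We first justify the definition of $m(X)$. A section $\Sigma$ meets one component of each fibre, and this component has multiplicity one. Since $K_X\cdot F=-2$, the $(-1)$-curves in a reducible fibre have total multiplicity at least two. So one of them misses $\Sigma$, and $\pi_\Sigma$ exists by induction. The numbers $m(\Sigma)$ are bounded below and have bounded denominators, so their minimum is attained.

Since $F$ is nef and $K_X\cdot F<0$, the bundle $K_X$ is not pseudo-effective. By Theorem \ref{WY}(1) and Corollary \ref{upgrade}, Theorem \ref{ruled} is therefore equivalent to the following statement.

\begin{theorem}\label{psef}
The divisor $-K_X$ is pseudo-effective if and only if one of the following holds:
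\begin{enumerate}
\item $m(X)\leq2-2g$;
\item $g=1$ and $X$ is minimal;
\item $g=1$ and $-K_X\equiv Z$ for a smooth curve $Z$ which is an unramified double cover of $C$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\pi_\Sigma:X\to S$, adjunction gives $-\pi_\Sigma^*K_S\equiv2\Sigma+(2-2g-\Sigma^2)F$. Hence
\[
-K_X\equiv2\Sigma+\big(2-2g-m(\Sigma)\big)F+\Big(\sum_p\tau_p(\Sigma)F_p-K_{X/S}\Big).
\]
The last bracket is effective, so (1) is sufficient. Condition (2) is sufficient by Theorem \ref{WY}, and (3) is clearly sufficient.

Conversely, let $-K_X\equiv P+N$ be the Zariski decomposition. Thus $P$ is nef, $N\geq0$ has negative definite support, and $P\cdot N=0$. Write $N=N_h+N_v$ for the horizontal and vertical parts, and put $Q=P+N_h$. Then $Q\cdot F=2$.

Let $\pi:X\to S$ be any birational morphism over $C$ to a $\P^1$-bundle. Let $\E_1,\dots,\E_l$ be the total transforms of the successive exceptional curves. Then $K_{X/S}=\sum\E_j$, and $\E_j\leq F_p$ if $\E_j$ lies over $p$. Put $\mu_j=Q\cdot\E_j\geq0$, so that $\pi^*\pi_*Q=Q+\sum\mu_j\E_j$. Write $\pi^*\pi_*N_v=\sum t_pF_p$, where $t_p\geq0$. Applying $\pi^*\pi_*$ to $-K_X\equiv Q+N_v$ gives
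\begin{equation}\label{key}
\sum_pt_pF_p=N_v+\sum_j(1-\mu_j)\E_j .
\end{equation}
This is an equality of divisors, because the difference of the two sides is $\pi$-exceptional and numerically trivial.

Suppose that a section $\Sigma$ has coefficient $c$ in $N$, and take $\pi=\pi_\Sigma$. The class $Q-c\Sigma$ is non-negative on $\Sigma$ and on all vertical curves. Also $\Sigma\cdot\E_j=0$. Therefore
\begin{equation}\label{mu}
\mu_j=(Q-c\Sigma)\cdot\E_j\leq(Q-c\Sigma)\cdot F=2-c,\qquad N_v\cdot\Sigma=\sum t_p .
\end{equation}

\smallskip
\noindent\emph{Case 1. Some horizontal curve $\Sigma$ has coefficient $c>1$ in $N$.} Since $Q\cdot F=2$, the curve $\Sigma$ is a section and $c\leq2$. By \eqref{key} and \eqref{mu}, $\sum t_pF_p\geq(c-1)K_{X/S}$. So $t_p\geq(c-1)\tau_p(\Sigma)$. By adjunction,
\[
2-2g=-(K_X+\Sigma)\cdot\Sigma=(c-1)\Sigma^2+(Q-c\Sigma)\cdot\Sigma+\sum t_p\geq(c-1)\,m(\Sigma).
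\]
As $0<c-1\leq1$ and $2-2g\leq0$, we get $m(\Sigma)\leq2-2g$. This is (1).

\smallskip
\noindent\emph{Case 2. $N_h\neq0$, and all its coefficients are at most $1$.} Let $Z$ be a component of $N_h$, with coefficient $c$. Then
\[
0=(K_X+P+N)\cdot Z=(2p_a(Z)-2)+(1-c)(-Z^2)+(P+N-cZ)\cdot Z .
\]
All three terms are non-negative, and $Z^2<0$. So $g=1$, $c=1$, and $Z$ is a smooth elliptic curve disjoint from the other components of $N$. Thus $N_h$ is a smooth unramified cover of $C$, of degree one or two.

Suppose that $N_h=\Sigma$ is a section, and take $\pi=\pi_\Sigma$. By \eqref{mu}, all $t_p$ vanish and $\mu_j\leq1$. Then \eqref{key} gives $N_v=0$. Hence
\[
0\leq P^2=(K_X+\Sigma)^2=-l-\Sigma^2 .
\]
Since $\sum_p\tau_p(\Sigma)\leq l$, we get $m(\Sigma)\leq0$. This is (1).

Suppose that $N_h$ has degree two. Then $P\cdot F=0$, so $P$ is a multiple of $F$ by the Hodge index theorem. As $P\cdot N_h=0$, we get $P\equiv0$. Take any $\pi$, and let $Y=\pi_*N_h$. The normalization of $Y$ is a union of elliptic curves. So $(K_S+Y)\cdot Y\geq0$, with equality only if $Y$ is smooth. On the other hand, $(K_S+Y)\cdot Y=-2\sum t_p$. Therefore all $t_p$ vanish and $Y$ is smooth, whence $\mu_j\leq1$. Now \eqref{key} gives $N_v=0$, so $-K_X\equiv N_h$. This is (3).

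\smallskip
\noindent\emph{Case 3. $N_h=0$.} For any $\pi$ we have
\[
8(1-g)=K_S^2=P^2+\sum\mu_j^2+4\sum t_p .
\]
So $g=1$, and all $\mu_j$ and $t_p$ vanish. Then \eqref{key} reads $N_v+K_{X/S}=0$, so $X=S$. This is (2).
\end{proof}

\section{Classification of complex surfaces with scalar-flat metrics}\label{secall}

We use the following results on class VII surfaces. The Enriques--Kodaira classification is taken from \cite{BHPV}.

\begin{enumerate}
\item[(a)] (Teleman \cite[Section 3]{Tel06}.) If $b_1(X)$ is odd, the kernel of $H^{1,1}_{BC}(X,\R)\to H^2(X,\R)$ is a line. It is spanned by a pseudo-effective class of positive degree. Every pseudo-effective class is the sum of an effective $\R$-divisor and a non-negative multiple of this class.

\item[(b)] A minimal class VII surface $S$ with $b_2=0$ is a Hopf surface or an Inoue surface \cite{Tel94}. For an Inoue surface, $c_1^{BC}(K_S)$ is non-zero and pseudo-effective. For a Hopf surface, some multiple of $-K_S$ is a non-zero effective divisor. If $S$ is minimal with $b_2>0$, then $K_S$ is not pseudo-effective. See \cite[Section 4.1]{Tel06}.

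\item[(c)] (Dloussky \cite{Dl}.) Let $S$ be minimal of class VII with $b_2>0$. If $H^0(S,K_S^{-k}\otimes L)\neq0$ for some $k\geq1$ and some flat line bundle $L$, then $S$ is a Kato surface.

\item[(d)] (See \cite{Nak,Po}.) A Kato surface is an Enoki surface, an Inoue--Hirzebruch surface, or an intermediate surface. In the last two cases its curves form a basis of $H^2(S,\Q)$. An Enoki surface contains a numerically trivial cycle $Z_0$ of rational curves, on whose components $K_S$ has degree zero. It has no other curve unless it is a parabolic Inoue surface. In that case there is one more curve $Z_1$, which is elliptic and disjoint from $Z_0$, and $K_S^{-1}=\mathcal O(Z_0+Z_1)$.
\end{enumerate}

\begin{lemma}\label{VII}
Let $\pi:X\to S$ be the minimal model of a class VII surface. Then $-K_X$ is pseudo-effective if and only if there is an $\R$-divisor $A$ on $S$ with
\begin{equation}\label{A}
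A\equiv-K_S,\qquad\deg A\leq\deg K_S^{-1},\qquad\pi^*A\geq K_{X/S}.
\end{equation}
Such a divisor is effective.
\end{lemma}

\begin{proof}
If $A$ exists, then $-K_S-A$ is pseudo-effective by (a). Hence so is
\[
-K_X=\pi^*(-K_S-A)+(\pi^*A-K_{X/S}).
\]
Conversely, by (a), write $c_1^{BC}(X)=[A']+\xi$. Here $A'\geq0$, and $\xi$ is pseudo-effective and numerically trivial. Put $A=\pi_*A'$. Pushing forward gives the first two conditions in \eqref{A}. The divisor $\pi^*A-K_{X/S}-A'$ is exceptional and numerically trivial, hence zero. This gives the third condition. Finally, $\pi^*A\geq0$ implies $A\geq0$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{all}]
By Corollary \ref{upgrade}, it suffices to check the criterion of Theorem \ref{WY}(1).

\smallskip
\noindent\emph{Case 1. The Kodaira dimension is non-negative.} Then $K_X$ is pseudo-effective, so the criterion becomes $c_1^{BC}(X)=0$. If this holds, an effective pluricanonical divisor has degree zero and therefore vanishes. So the criterion says that $K_X$ is torsion. This is (1).

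\smallskip
\noindent\emph{Case 2. $X$ is rational or ruled.} Irrational ruled surfaces are covered by Theorem \ref{ruled}. If $X$ is rational, then $K_X$ is not pseudo-effective. We recall why a pseudo-effective $-K_X$ has an effective multiple \cite{Sa}. Let $-K_X=P+N$ be the Zariski decomposition, and let $k\geq1$ be such that $kP$ is integral. Then $h^2(kP)=h^0(K_X-kP)=0$. Riemann--Roch gives
\[
h^0(kP)\geq1+\tfrac12(k^2+k)P^2\geq1 .
\]
So $H^0(X,K_X^{-k})\neq0$. The converse is clear, and we obtain (2).

\smallskip
\noindent\emph{Case 3. $X$ is of class VII.} Pulling back and pushing forward shows that $K_X$ is pseudo-effective if and only if $K_S$ is. If $S$ is an Inoue surface with $b_2=0$, then $c_1^{BC}(K_X)$ is non-zero and pseudo-effective by (b). So $X$ has no scalar-flat metric. In all other cases $K_X$ is not pseudo-effective. Thus $X$ has a scalar-flat metric exactly when \eqref{A} has no solution.

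Let $S$ be a Hopf surface. Since $b_2(S)=0$, the first condition in \eqref{A} is empty, and distinct irreducible curves are disjoint. The third condition says that every blown-up point lies on a curve and that $A\geq\sum\tau_ZZ$. This gives (4).

Let $b_2(S)>0$, and suppose that \eqref{A} has a solution $A$. The condition $A\equiv-K_S$ is a linear system with rational coefficients. So it also has an effective rational solution. Topologically trivial line bundles on $S$ are flat, so $S$ is a Kato surface by (c). There are three possibilities.
\begin{itemize}
\item $S$ is an Enoki surface which is not parabolic. Then $K_S\cdot A=0$ by (d). This contradicts $K_S^2=-b_2(S)$.
\item $S$ is a parabolic Inoue surface. Then $A=Z_1+tZ_0$, and the degree condition says that $t\leq1$. So $A\leq A_S$, and $A_S$ also solves \eqref{A}.
\item $S$ is an Inoue--Hirzebruch or intermediate surface. Then $A=A_S$.
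\end{itemize}
Hence \eqref{A} is solvable if and only if $A_S$ is defined and solves it. This gives (5).
\end{proof}

\begin{remark}
For parabolic Inoue and Inoue--Hirzebruch surfaces one has $\deg A_S=\deg K_S^{-1}$. Among intermediate surfaces both strict inequalities occur; see \cite[Section 4]{Po}.

A proposition in Section 4.1 of the arXiv version of \cite{Tel06} asserts that $-K_X$ is never pseudo-effective on a blown-up primary Hopf surface. This needs a restriction on the blown-up points, as in Theorem \ref{all}(4). Indeed, $-K_X$ is effective if one blows up a single point of an anticanonical divisor.
\end{remark}

\section{Examples}\label{exs}

\begin{example}
Let $X$ be the blow-up of a $\P^1$-bundle $S_0\to C$ at points $x_1,\dots,x_l$ lying in distinct fibres. For every section, $\tau_p=1$ at these fibres. Hence
\[
m(X)=\min_\Sigma\big(\Sigma^2+\#\{j:x_j\notin\Sigma\}\big),
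\]
where $\Sigma$ runs over the sections of $S_0$.

Now let $S_0=C\times\P^1$, with $C$ elliptic. Then $m(X)\leq0$ exactly when all the points lie on one constant section. Condition (3) of Theorem \ref{psef} holds exactly when they lie on the union of two constant sections. So $X$ has a scalar-flat pluriclosed metric if and only if the points $x_j$ have at least three distinct images in $\P^1$.
\end{example}

In higher dimensions we obtain the exact range for projective bundles over curves. It contains the sufficient conditions of \cite[Theorems 4.1 and 7.2]{WY}.

\begin{proposition}
Let $\mathscr E$ be a vector bundle of rank $n\geq3$ over a curve of genus $g$, and let $X$ be its bundle of hyperplanes. Let $\mu_{\max}(\mathscr E)$ be the largest slope of a subbundle. Then $X$ has a scalar-flat Hermitian metric if and only if it has a scalar-flat balanced metric, if and only if
\[
n\,\mu_{\max}(\mathscr E)-\deg\mathscr E<2g-2 .
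\]
\end{proposition}

\begin{proof}
Let $\xi$ be the class of $\mathcal O_{\mathscr E}(1)$ and $F$ the class of a fibre. The pseudo-effective cone is spanned by $F$ and $\xi-\mu_{\max}(\mathscr E)F$; see \cite{Ful}. We have $-K_X\equiv n\xi-(2g-2+\deg\mathscr E)F$. So $K_X$ is never pseudo-effective, and $-K_X$ fails to be pseudo-effective exactly in the stated range. Now apply Theorem \ref{WY}(1) and Corollary \ref{upgrade}.
\end{proof}

\noindent If $\mathscr E$ lies in this range and is not polystable, then $X$ has scalar-flat balanced metrics but no scalar-flat K\"ahler metric \cite{ACGT}.

\begin{thebibliography}{ACGT}

\bibitem[ACS]{ACS} D. Angella, S. Calamai and C. Spotti, On the Chern--Yamabe problem, Math. Res. Lett. 24 (2017).

\bibitem[ACGT]{ACGT} V. Apostolov, D. Calderbank, P. Gauduchon and C. T{\o}nnesen-Friedman, Extremal K\"ahler metrics on projective bundles over a curve, Adv. Math. 227 (2011).

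\bibitem[Ar]{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, J. Math. Pures Appl. 36 (1957).

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, Compact complex surfaces, 2nd ed., Springer, 2004.

\bibitem[CRS]{CRS} I. Chiose, R. R\u asdeaconu and I. \c Suvaina, Balanced metrics on uniruled manifolds, arXiv:1408.4769.

\bibitem[CY]{CY} A counterexample to the Chern--Yamabe conjecture in positive Gauduchon degree, preprint, arXiv:2612.14402.

\bibitem[Dl]{Dl} G. Dloussky, On surfaces of class $\mathrm{VII}_0^+$ with numerically anticanonical divisor, Amer. J. Math. 128 (2006).

\bibitem[FWW]{FWW} J. Fu, Z. Wang and D. Wu, Form-type Calabi--Yau equations, Math. Res. Lett. 17 (2010).

\bibitem[Ful]{Ful} M. Fulger, The cones of effective cycles on projective bundles over curves, Math. Z. 269 (2011).

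\bibitem[FG]{FG} E. Fusi and F. Giusti, Blowing up Chern--Ricci flat balanced metrics, arXiv:2410.22241.

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, Elliptic partial differential equations of second order, 2nd ed., Springer, 1983.

\bibitem[G\"u]{Gu} M. G\"unther, On the perturbation problem associated to isometric embeddings of Riemannian manifolds, Ann. Global Anal. Geom. 7 (1989).

\bibitem[KL]{KL} C. Koca and M. Lejmi, Hermitian metrics of constant Chern scalar curvature on ruled surfaces, arXiv:1910.09353.

\bibitem[LS]{LS} C. LeBrun and M. Singer, Existence and deformation theory for scalar-flat K\"ahler metrics on compact complex surfaces, Invent. Math. 112 (1993).

\bibitem[Mi]{Mi} M. L. Michelsohn, On the existence of special metrics in complex geometry, Acta Math. 149 (1982).

\bibitem[Nak]{Nak} I. Nakamura, On surfaces of class $\mathrm{VII}_0$ with curves, Invent. Math. 78 (1984).

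\bibitem[Nash]{Nash} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954).

\bibitem[Op]{Op} OpenAI, Global spherical shells on minimal surfaces of class VII, preprint, 2026.

\bibitem[Po]{Po} M. Pontecorvo, First Chern class and birational germs of Kato surfaces, arXiv:1809.10384.

\bibitem[Sa]{Sa} F. Sakai, Anticanonical models of rational surfaces, Math. Ann. 269 (1984).

\bibitem[STW]{STW} G. Sz\'ekelyhidi, V. Tosatti and B. Weinkove, Gauduchon metrics with prescribed volume form, Acta Math. 219 (2017).

\bibitem[Tel94]{Tel94} A. Teleman, Projectively flat surfaces and Bogomolov's theorem on class $\mathrm{VII}_0$ surfaces, Internat. J. Math. 5 (1994).

\bibitem[Tel06]{Tel06} A. Teleman, The pseudo-effective cone of a non-K\"ahlerian surface and applications, Math. Ann. 335 (2006); arXiv:0704.2948.

\bibitem[To]{To} V. Tosatti, Non-K\"ahler Calabi--Yau manifolds, Contemp. Math. 644 (2015).

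\bibitem[WY]{WY} J. Wang and X. Yang, RC-positivity and scalar-flat metrics on ruled surfaces, arXiv:1809.01105.

\bibitem[WN]{WN} D. Witt Nystr\"om, Duality between the pseudoeffective and the movable cone on a projective manifold, J. Amer. Math. Soc. 32 (2019).

\bibitem[Yang]{Yang} X. Yang, Scalar curvature on compact complex manifolds, Trans. Amer. Math. Soc. 371 (2019).

\bibitem[Yau82]{Yau82} S.-T. Yau, Problem section, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton, 1982.

\end{thebibliography}
\end{document}
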